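\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{propn}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\Ang}{\operatorname{Ang}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\step}[1]{\medskip\noindent\textbf{STEP #1:}}

\begin{document}

\title[Open books for dynamically convex flows]{All periodic orbits of a dynamically convex Reeb flow bind open books}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every link of periodic orbits of a dynamically convex Reeb flow on $S^3$ is the binding of an open book whose pages are global surfaces of section. Nothing is assumed about knot types or non-degeneracy. On strictly convex energy levels in $\R^4$ the flow is moreover right-handed, and so is the lifted geodesic flow of any sphere pinched by more than $1/4$. Dynamical convexity alone does not imply right-handedness: we construct a $C^\infty$ counterexample.
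\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Which periodic orbits on a strictly convex energy level in $\R^4$ bound a global surface of section? We show that all of them do.

\begin{defn}
Let a flow on a closed $3$-manifold be given. A compact embedded surface is a \emph{global surface of section} if its boundary is a union of periodic orbits, its interior is transverse to the flow, and every trajectory meets it at arbitrarily large positive and negative times.
\end{defn}

Let $\lambda$ be a smooth contact form on $S^3$, which we orient by $\lambda\wedge d\lambda$. Periodic Reeb orbits are taken simply covered and oriented by the flow, and angles are measured in full turns. We write $\rho(\gamma)$ for the rotation number of the linearized flow along $\gamma$ in a global frame of $\xi=\ker\lambda$. The rotation number in the Seifert framing is $\theta(\gamma)=\rho(\gamma)+\slk(\gamma)$, where $\slk$ is the self-linking number. The form is \emph{dynamically convex} if all Conley--Zehnder indices are at least $3$, or equivalently if $\rho(\gamma)>1$ for all $\gamma$.

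Hofer, Wysocki and Zehnder \cite{HWZ} showed that strictly convex energy levels are dynamically convex, and that dynamical convexity yields a disk-like global surface of section. The possible boundaries of such disks were determined in \cite{fast} for non-degenerate forms, and in \cite{systems} in general.

\begin{theorem}[Hryniewicz]\label{old}
A periodic orbit of a dynamically convex contact form on $S^3$ bounds a disk-like global surface of section exactly when it is unknotted and has self-linking number $-1$.
\end{theorem}

Hryniewicz, Salom\~ao and Siefring \cite{HSS1} found global surfaces of section for links all of whose components are of this kind, and for asymptotic limits of fast planes. They raised the question whether every link of periodic orbits bounds one. In \cite{HSS2} they excluded certain transverse knot types, by showing that a symplectically slice orbit is an unknot with $\slk=-1$. Abbondandolo, Edtmair and Kang \cite{AEK} proved that on a strictly convex level the orbits of least action bound disk-like sections. Our first result removes all conditions on the orbits.

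\begin{theorem}\label{thmA}
Let $\lambda$ be a dynamically convex contact form on $S^3$, possibly degenerate. Every non-empty finite union $L$ of periodic orbits is the binding of an open book whose pages are global surfaces of section. The pages have Euler characteristic $-\slk(L)$.
\end{theorem}

So any two periodic orbits link positively, and every periodic orbit $\gamma$ is a fibered knot of genus $(\slk(\gamma)+1)/2$. Theorem~\ref{old} is the case of genus zero, and each of its two conditions implies the other.

Ghys \cite{ghys} obtained the conclusion of Theorem~\ref{thmA} for \emph{right-handed} flows. A flow is right-handed if $\theta(\gamma)>0$ for every periodic orbit, and any two ergodic invariant measures, not both carried by one periodic orbit, have positive asymptotic linking number; see \cite{FH}. Question~1 of \cite{HSS1} asks whether dynamically convex Reeb flows are right-handed. Florio and Hryniewicz \cite{FH} proved this under a pinching condition. We replace pinching by positivity of the mean rotation:
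\begin{itemize}
\item[(U)] There are $c,C>0$ such that along every trajectory of duration $T$, every non-zero vector of $\xi$ turns by at least $cT-C$ in a global frame.
\end{itemize}

\begin{theorem}\label{thmB}
A dynamically convex Reeb flow on $S^3$ satisfying \textup{(U)} is right-handed.
\end{theorem}

On a compact convex hypersurface of positive curvature in $\R^4$, the linearized flow turns with positive speed in a suitable global frame \cite{HWZ,FH}. The same holds for the geodesic flow of a positively curved sphere, by the Jacobi equation. That flow lifts to a dynamically convex flow if $K_{\min}/K_{\max}>1/4$ \cite{HP}.

\begin{cor}
The Hamiltonian flow on every compact convex energy level of positive curvature in $\R^4$ is right-handed. So is the lift to $S^3$ of the geodesic flow of every positively curved Riemannian $2$-sphere with $K_{\min}/K_{\max}>1/4$.
\end{cor}

The second statement was known with the constant $0.7225$ \cite{FH}. Dehornoy and Rechtman \cite{DR} proved it for spheres of revolution, and showed that $1/4$ cannot be lowered. Hence the optimal pinching constant asked for in \cite{FH} is $1/4$.

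Condition (U) cannot be dropped, so the question from \cite{HSS1} has a negative answer.

\begin{theorem}\label{thmC}
There is a $C^\infty$ dynamically convex contact form on $S^3$ whose Reeb flow is not right-handed.
\end{theorem}

\noindent\textbf{Organization of the article.} Section~\ref{outline} describes the proofs and their sources. Section~\ref{basic} reduces the problem to area-preserving flows on a disk. Sections~\ref{compact} and~\ref{fredholm} contain the analysis, which is applied in Section~\ref{positive}. Theorems~\ref{thmA}, \ref{thmB} and~\ref{thmC} are proved in Sections~\ref{books}, \ref{right} and~\ref{example}.

\section{Outline of main arguments}\label{outline}

One disk-like section turns periodic orbits into closed braids. The proof of Theorem~\ref{thmA} then has an analytic half and a topological half.

\subsection{Quasipositive orbits link positively}
A quasipositive braid bounds a pseudo-holomorphic curve, usually with genus; this goes back to Rudolph \cite{rudolph}. Dynamical convexity is exactly the inequality needed to move any such curve at any of its points. Together with compactness, this forces the curves to meet the cylinder over any other orbit.

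This scheme follows \cite{fast}, and the zero count behind it is the automatic transversality of \cite{HLS,wendl}. In positive genus one must also deform singular curves. For this we describe curves by Weierstrass polynomials, as Siebert and Tian do in \cite{ST}, and use Schauder's fixed point theorem.

\subsection{All orbits are quasipositive}
The exterior of a closed braid in the solid torus is fibered by punctured disks. Classes in the closed Thurston cone of this fibration are represented by surfaces made of positive bands \cite{thurston,BF}. By the first half, the non-negative rational classes of that cone carry cross-sections to a suitable flow, so they are interior points. The cone therefore contains the whole positive quadrant.

\subsection{Invariant measures}
Under (U), recurrent trajectories can be closed, and even given some negative twisting, without losing dynamical convexity. This proves Theorem~\ref{thmB}. The example in Theorem~\ref{thmC} is an infinite cascade of cables, in the sense of \cite{GST}, all of which are unknots. It is made smooth by using commutators and exponential stretching, an idea taken from work on distortion in diffeomorphism groups \cite{CF,avila}.

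\section{Basic definitions and facts}\label{basic}

\subsection{Disk flows and planar flows}
Let $\D\subset\C$ be the closed unit disk.

\begin{defn}
A \emph{disk flow} is a smooth vector field $\partial_t+X_t$ on $\R/\Z\times\D$, tangent to the boundary, with two properties. It has positive rotation number on the boundary. It lies in the kernel of a closed $2$-form $\Omega$ whose restriction to each fiber is $1-|w|^2$ times a positive area form.

A \emph{planar flow} is a $1$-periodic Hamiltonian vector field $X_t$ on $\C$ which, outside a compact set, generates a rigid rotation with positive speed.
\end{defn}

In both cases $f$ denotes the time-one map. We only consider periodic orbits and invariant measures in the interior. An orbit $\gamma$ is viewed both as a closed braid and as a finite set, with $n(\gamma)$ points. Its \emph{torsion} $\tau(\gamma)$ is the rotation number of the linearized flow over the time $n(\gamma)$, in the constant frame. The flow is \emph{$m$-convex} if
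\begin{equation}\label{convex}
\tau(\gamma)+n(\gamma)>1
\end{equation}
whenever $n(\gamma)\le m$, and \emph{convex} if this holds for all $m$. Inequality \eqref{convex} passes to iterates of $\gamma$. By continuity of rotation numbers, $m$-convexity survives $C^1$-small perturbations supported in a given compact part of the interior.

For $y\ne y'$ let $\Ang(y,y')$ be the variation of $\arg(y(t)-y'(t))$ along the two trajectories for $t\in[0,1]$. This function is continuous and bounded. For $f$-invariant measures not sharing an atom put
\[
\lk(\mu,\nu)=\iint\Ang\,d\mu\,d\nu .
\]
A finite union of orbits is identified with its counting measure. For two orbits this gives the usual linking number of closed braids.

\begin{lemma}\label{model}
Let $\lambda$ be dynamically convex. There is a periodic orbit $P_0$, unknotted with $\slk(P_0)=-1$, such that the flow on $S^3\setminus P_0$ is a time change of the interior of a convex disk flow. Moreover:
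\begin{enumerate}
\item Linking numbers in $S^3$ are given by $\lk$, and $\gamma$ links $P_0$ exactly $n(\gamma)$ times.
\item Along a trajectory making $n$ returns, rotation in a global frame equals rotation in the constant frame plus $n$, up to an error which is bounded when the end points lie in a given compact part of the interior. In particular $\rho=\tau+n$.
\item $\theta(\gamma)$ is $\tau(\gamma)$ plus the exponent sum of the braid $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{HWZ} and \cite[Section 2.3]{FH} some such $P_0$ bounds a $\partial$-strong disk-like section. This means that the disk lifts to a cross-section of the flow on the real oriented blow-up of $S^3$ along $P_0$. Identify the blow-up with $\R/\Z\times\D$ so that the flow is transverse to the fibers and the $t$-circles on the boundary are homotopic to meridians of $P_0$.

The pull-back $\Omega$ of $d\lambda$ vanishes to exactly first order on the boundary, because the volume form does. The boundary rotation number is positive because the flow moves forward along $P_0$. The $t$-circles are pairwise unlinked, which gives (1) and (3). Along a small meridian the direction pointing away from $P_0$ is constant in the disk frame, and turns once in a global frame. This gives (2).
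\end{proof}

Consider two trajectories making $n$ and $n'$ returns, closed by short arcs. Their linking number is $\sum_{i<n,\,j<n'}\Ang(f^iy,f^jy')+O(n+n')$. By the ergodic theorem, the asymptotic linking number of two ergodic measures is therefore $\lk(\mu,\nu)$ divided by the two mean return times; see \cite{GG,FH}.

\subsection{Modifications}

\begin{lemma}\label{planar}
Given finitely many periodic orbits of an $m$-convex disk flow, there is an $m$-convex planar flow with periodic orbits forming the same braid.
\end{lemma}

\begin{proof}
Average the angular coordinate on the boundary over a long time of the flow. This gives a $t$-dependent angular coordinate $\vartheta$ with $\dot\vartheta>0$. Extend it to a collar, and let $\sigma\ge0$ be the function vanishing on the boundary for which $\Omega=d\vartheta\wedge d\sigma$ on fibers. Then $\sqrt\sigma$ is a smooth boundary defining function, and $\Omega=d\vartheta\wedge d\sigma+d(\sigma h)\wedge dt$ with $h$ smooth in $(t,\vartheta,\sqrt\sigma)$. With $u=\log\sigma$ the flow is
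\[
\dot\vartheta=h+h_u,\qquad \dot u=-h_\vartheta ,
\]
and $h>0$ near the boundary.

Replace $h$ by $(1-\chi(\epsilon u))h+\chi(\epsilon u)$, where $0\le\chi\le1$, $\chi=1$ on $(-\infty,-2]$ and $\chi=0$ on $[-1,\infty)$. For small $\epsilon$, an orbit of period at most $m$ meeting the modified region stays in $\{u\le-1/(2\epsilon)\}$. There $h$ is bounded below by a positive constant, $h_\vartheta$ and $h_{\vartheta\vartheta}$ are bounded, and $h_u,h_{uu},h_{u\vartheta}=O(\epsilon)$. So the orbit winds $k\ge1$ times in $\vartheta$, and the linearized flow preserves the direction $\partial_u$ up to $O(\epsilon)$. Hence $\tau\ge k-\frac12-O(\epsilon)>0$, and \eqref{convex} holds.

Near the boundary the new Hamiltonian is $\sigma$, and we extend it by this formula to $\sigma<0$. Moser's theorem, with $t$ as a parameter, makes the area forms on the fibers standard.
\end{proof}

In the rigid region of a planar flow we may replace the speed by any positive function of the radius. Periodic orbits there have $\tau\ge1$, so $m$-convexity is kept.

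\begin{lemma}\label{twist}
Let $\gamma$ be a periodic orbit of an $m$-convex flow of either kind, and let $\tau'>\tau(\gamma)$ with $\tau'\notin\frac12\Z$. One can modify the flow in an arbitrarily small neighborhood of $\gamma$, keeping it $m$-convex, so that $\gamma$ has torsion $\tau'$ and a linear return map in local coordinates.
\end{lemma}

\begin{proof}
After a $C^1$-small perturbation, the return map equals its linear part $A$ near the origin of a Darboux chart. Let $R_\beta$ be the rotation by $\beta$. The rotation number of $AR_\beta$ is continuous, non-decreasing and unbounded in $\beta$. So it equals $\tau'$ for some $\beta_0>0$.

Compose the return map with $g(w)=R_{\beta_0\chi(\epsilon\log|w|)}w$, with $\chi$ as above. For small $\epsilon$, an orbit of period at most $m$ meeting the support of $g$ stays in the linear zone. It has period $k\,n(\gamma)$ for some $k\ge1$. Along it, $Dg$ is within $O(\epsilon)$ of a single rotation $R_\beta$ with $\beta\ge0$. Its torsion is therefore at least $k\tau(\gamma)-o(1)$, and \eqref{convex} holds.
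\end{proof}

If $\tau'=k/p$ in lowest terms with $p\ge3$, then the nearby orbits have period $p\,n(\gamma)$. They are \emph{$(p,k)$-cables} of $\gamma$: the strand of $\gamma$ is replaced by $p$ strands turning by $k/p$ in total.

\subsection{Quasipositive braids}
Let $\sigma_1,\sigma_2,\dots$ be the counterclockwise generators of the braid group. A \emph{band} is a conjugate of $\sigma_1$, and a braid is \emph{quasipositive} if it is a product of bands. This property is preserved by conjugation and by inserting a band anywhere.

\section{Compactness}\label{compact}

In this section and the next we assume the following.
\begin{itemize}
\item[(H)] $X_t$ is an $m$-convex planar flow, and all fixed points of $f,\dots,f^m$ are non-degenerate. The rotation angle $r$ of $f$ at infinity lies in $(0,1/m)$. The set $L$ is a union of periodic orbits, has $m$ points and is a quasipositive braid. The periodic orbit $\delta$ has $n(\delta)>m$.
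\end{itemize}
We reparametrize time so that $X_t=0$ for $t$ near $0$. Then $X_t(w)=2\pi i\,r(t)w$ for large $w$, with $\int_0^1r(t)\,dt=r$.

\subsection{Curves}
Write $x=e^{2\pi(s+it)}$ and $\dbar=\partial/\partial\bar x$. On $|x|\ge1$, Floer's equation $\partial_sw+i(\partial_tw-X_t(w))=0$ reads
\begin{equation}\label{floer}
\dbar w=b(x,w),
\end{equation}
with $b=iX_t(w)/(4\pi\bar x)$. For large $w$ this is $b=-\kappa w$, where $\kappa=\dbar G/G$, $G=|x|^re^{i\psi(t)}$ and $\psi'=2\pi(r-r(t))$. Extend $G$ to a smooth function without zeros on $\C$.

Since $L$ is quasipositive, it bounds a smooth embedded surface over $|x|\le1$ which projects as an $m$-fold branched cover \cite{rudolph}. There is one branch point for each band, with local model $(w-w_*)^2=x-x_*$. We take the surface independent of $s$ near $|x|=1$, and continue it by the cylinders over $L$. The function $\dbar w$ is smooth on it, and vanishes near the branch points. Hence we can extend $b$ smoothly to $\C\times\C$ so that this surface solves \eqref{floer} and
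\[
b=-\kappa w+b_0,\qquad b_0=0\ \text{ for }|w|\ge R_0,\qquad |b_0|+|D_wb|\le\frac{C}{1+|x|}.
\]

\begin{defn}
A \emph{curve} of degree $d\le m$ is a monic polynomial $p(x,w)=\prod_{i=1}^d(w-w_i)$ whose coefficients are bounded continuous functions of $x\in\C$, and which satisfies
\begin{equation}\label{poly}
\dbar p=-\sum_i b(x,w_i)\prod_{j\ne i}(w-w_j)
\end{equation}
in the sense of distributions. We allow $p=1$.
\end{defn}

The right side of \eqref{poly} is continuous, so the coefficients are in $W^{1,q}_{loc}$ for all $q<\infty$. Where the roots are distinct, \eqref{poly} says that each of them solves \eqref{floer}. Products of curves of total degree at most $m$ are curves. The surface above is a curve $p_L$ of degree $m$.

\begin{lemma}\label{structure}
Every curve is a product of \emph{irreducible} ones. An irreducible curve is given by a connected branched cover $\pi:\Sigma\to\C$ with finitely many critical points, and a smooth function $w$ on $\Sigma$ which solves \eqref{floer} and separates the sheets over all but finitely many $x$. On each end of $\Sigma$, $w$ converges exponentially as $s\to\infty$ to an iterate of a periodic orbit.
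\end{lemma}

\begin{proof}
Let $d_0$ be the largest number of distinct roots, attained on an open set $U$. On $U$ the multiplicities are locally constant, and \eqref{poly} shows that the distinct roots solve \eqref{floer}. The function
\[
\Delta=\sum_{|I|=d_0}\ \prod_{i<j,\ i,j\in I}(w_i-w_j)^2
\]
is a polynomial in the coefficients and vanishes exactly off $U$. On $U$ it is a locally constant multiple of the discriminant of the distinct roots. Its derivative vanishes almost everywhere off $U$. Hence $\dbar\Delta=A\Delta$ with $|A|\le C/(1+|x|)$.

The Cauchy transform, normalized to converge at infinity, gives a continuous $g$ with $\dbar g=A$ and $|g|\le C\log(2+|x|)$. Then $e^{-g}\Delta$ is entire with polynomial growth, so $\C\setminus U$ is finite. The distinct roots form a covering of $U$, which we complete to a branched cover of $\C$. The bounded function $w$ solves \eqref{floer} across the added points, and is smooth by elliptic regularity.

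On an end, $w$ is a bounded solution of Floer's equation. Its derivatives are bounded, hence so is its action, and its energy is finite. Exponential convergence follows from non-degeneracy \cite{salamon}.
\end{proof}

Let $\ell(p)$ be the linking number of $\delta$ with the sum of the limits of $p$, counted with multiplicity. These limits differ from $\delta$, because $n(\delta)>m$. The function $\ell$ is additive and takes finitely many values, and $\ell(p_L)=\lk(L,\delta)$.

Let $y_k(t)$ be the points of $\delta$ at time $t$, and put $p^\delta(x)=\prod_kp(x,y_k(t))$ for $|x|\ge1$. Each $y_k$ solves \eqref{floer}, so \eqref{poly} gives $|\dbar p^\delta|\le C|p^\delta|$. By the similarity principle the zeros of $p^\delta$ are isolated and count positively. If $p^\delta$ has no zero on the circle $|x|=R$, then
\begin{equation}\label{count}
\ell(p)=\operatorname{wind}_{|x|=R}(p^\delta)+\#\{\text{zeros of $p^\delta$ in }|x|>R\},
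\end{equation}
where zeros are counted with multiplicity.

\subsection{Limits of curves}

\begin{propn}\label{cpt}
Let $p_k$ be curves of degree $d$. After passing to a subsequence, there are constants $c_k>0$, a curve $p$ of degree at most $d$, and a continuous function $u$ on $\C$ without zeros, such that $c_kp_k\to up$ locally uniformly. For large $k$ we have $\ell(p)\le\ell(p_k)$. This inequality is strict if $p_k^\delta$ has a zero $x_k$ with $x_k\to\infty$.
\end{propn}

\begin{proof}
Write a monic solution of \eqref{poly} as $\sum_la_lw^{d-l}$, with $a_0=1$. Only roots with $|w_i|\le R_0$ contribute to the $b_0$ term, so
\begin{equation}\label{triangle}
|\dbar(G^la_l)|\le C(1+|x|)^{rl-1}\max_{j<l}|a_j|\qquad(1\le l\le d).
\end{equation}
Here $0<rl<1$. The Cauchy transform with kernel $\frac1\pi\big(\frac1{x-x'}+\frac1{x'}\big)$ takes a function bounded by $(1+|x|)^{rl-1}$ to one bounded by $C|x|^{rl}$. Liouville's theorem and induction on $l$ give the following: if $G^la_l=o(|x|)$ for all $l$, then
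\begin{equation}\label{bound}
\sup|a_l|\le C\max_{j\le l}|a_j(0)| .
\end{equation}

Choose $c_k$ so that the largest coefficient of $c_kp_k(0,\cdot)$ has modulus $1$. By \eqref{triangle} and \eqref{bound}, a subsequence of $c_kp_k$ converges locally uniformly to a polynomial $q$ with bounded coefficients. Let $l_0$ be the first index whose coefficient $u$ does not vanish at $x=0$. The earlier coefficients vanish identically, by \eqref{bound}. Then $G^{l_0}u$ is entire and $o(|x|)$, so it is a non-zero constant.

For $q=c_kp_k$, equation \eqref{poly} can be written as
\[
\dbar q=\kappa\,(w\,\partial_wq-d\cdot q)-\sum_i b_0(x,w_i)\frac{q}{w-w_i}.
\]
This passes to the limit, because $b_0$ vanishes at roots escaping to infinity. Since $\dbar u=-l_0\kappa u$, the monic polynomial $p=q/u$ solves \eqref{poly} in degree $d-l_0$. Its coefficients satisfy $G^la_l=O(|x|^{r(l+l_0)})=o(|x|)$, so they are bounded by \eqref{bound}.

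Finally take $R$ so large that $p^\delta\ne0$ on $|x|\ge R$. Since $u$ has no zeros on $\C$, the winding number of $p_k^\delta$ on $|x|=R$ is $\ell(p)$ for large $k$. Now apply \eqref{count}.
\end{proof}

\section{Fredholm theory}\label{fredholm}

\begin{propn}\label{move}
Let $x_0>1$ be real, let $w_0$ be a root of a curve $p$ over $x_0$, and let $y\ne w_0$. There is a curve $p'$ of the same degree, with $\ell(p')=\ell(p)$, which has a root over $x_0$ strictly closer to $y$ than $w_0$ is.
\end{propn}

\begin{proof}
We may assume that $p$ is irreducible. Choose $\zeta_0\in\Sigma$ with $\pi(\zeta_0)=x_0$ and $w(\zeta_0)=w_0$. Note that $b=0$ for $x$ near $x_0$. Call $\zeta_0$ and the critical points of $\pi$ \emph{special}.

\step{1} \emph{The equation for nearby curves.}
Near a special point, $\pi=x_*+\zeta^k$. Over $0<|x-x_*|\le2\varrho$, with $\varrho$ small, the $k$ branches $w_1,\dots,w_k$ of $w$ are distinct. Let $\varphi$ be a function on $\Sigma$ minus the special points, with branches $\varphi_i$. Put
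\[
P=\prod_i(w-w_i),\qquad P_\varphi=P-\sum_i\varphi_i\prod_{j\ne i}(w-w_j).
\]
On the annulus $\varrho\le|x-x_*|\le2\varrho$, and for small $\varphi$, the roots of $P_\varphi$ are $w_i+\varphi_i+Q_i$. Here $Q_i=O(|\varphi|^2)$ is smooth in $x$ and holomorphic in $(\varphi_1,\dots,\varphi_k)$.

Define a monic polynomial $p_\varphi$ by listing its roots. On the inner disks $|x-x_*|<\varrho$ take the roots of $P_\varphi$. On the annuli take $w+\varphi+\chi(x)Q$, where $\chi$ goes from $1$ to $0$. On the rest of $\Sigma$ take $w+\varphi$. We require that these roots solve \eqref{floer} outside the inner disks, and that each $P_\varphi$ solves \eqref{poly} on its punctured inner disk.

Outside the inner disks this condition has the form $\dbar\varphi=F(x,\varphi)$, where on the annuli one solves a linear system for $\dbar\varphi$. On an inner disk, both sides of \eqref{poly} have degree less than $k$ in $w$. So it suffices to impose it at $w=w_1,\dots,w_k$. If $w_j'$ are the roots of $P_\varphi$, this gives
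\[
\dbar\big[P_\varphi(x,w_i)\big]=\sum_j\big(b(x,w_i)-b(x,w_j')\big)\prod_{l\ne j}(w_i-w_l').
\]
The right side is continuous in $\varphi$ and bounded by $C|P_\varphi(x,w_i)|$. Moreover $P_\varphi(x,w_i)=-\varphi_i\prod_{j\ne i}(w_i-w_j)$, and $\dbar$ of the last product is bounded by $C$ times the product. So again the condition is $\dbar\varphi=F(x,\varphi)$, with $F$ continuous in $\varphi$. We record three properties:
\begin{itemize}
\item $|F_i|\le C|\varphi_i|$ on the inner disks;
\item $F=0$ on the inner disk at $\zeta_0$;
\item $N(\varphi):=F-D_wb\cdot\varphi=O(|\varphi|^2/(1+|x|))$ for small $\varphi$, uniformly outside any neighborhood of the special points.
\end{itemize}

\step{2} \emph{The linearized equation.}
Let $D\varphi=\dbar\varphi-D_wb\cdot\varphi$. We regard $D$ as a real-linear Cauchy--Riemann operator acting on the $1$-form $\varphi\,d\pi$. In local coordinates on $\Sigma$ its zeroth order term is bounded. On an end it is a multiple of $\partial_s-A_s$, where $A_s=-i\partial_t+iDX_t(w)$ converges exponentially to a non-degenerate self-adjoint operator.

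Fix $\nu'>0$ smaller than the moduli of all eigenvalues of these limit operators. Let $\mathcal E$ consist of those $\varphi$ for which $\varphi\,d\pi$ is locally $W^{1,4}$ and vanishes at $\zeta_0$, and $e^{\nu's}\varphi\in W^{1,4}$ on the ends. Then $D$ is Fredholm from $\mathcal E$ to the corresponding weighted $L^4$ space. We claim that it is onto.

Otherwise there is a function $\eta\ne0$ on $\Sigma$, in the dual space, such that
\[
\operatorname{Re}\int_\Sigma\eta\,D\varphi\ \tfrac i2\,d\pi\wedge d\bar\pi=0\qquad\text{for all }\varphi\in\mathcal E .
\]
Away from $\zeta_0$ it solves a Cauchy--Riemann type equation, so its zeros are isolated and positive. At $\zeta_0$ it has at most a simple pole, because it is locally in $L^{4/3}$. The sum of its winding numbers along the ends is therefore at least $-1$.

Consider an end of degree $d_e$, whose limit has torsion $\tau_e$ over the time $d_e$. There $\overline{x\eta}$ is an exponentially decaying solution of $\partial_s+A_s$. For large $s$ it winds like an eigenfunction with positive eigenvalue \cite[Theorem 6.1]{fast}. Such eigenfunctions wind at least $\lceil\tau_e\rceil$ times \cite{props2}. Hence $\eta$ winds at most $-\lceil\tau_e\rceil-d_e$ times. By \eqref{convex} this is at most $-2$ on every end, a contradiction. Let $\mathcal G$ be a bounded right inverse of $D$.

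\step{3} \emph{The fixed point.}
Let $k$ and $P$ now refer to $\zeta_0$. Let $\varphi^*$ equal $(y-w_0)^k/\partial_wP(x,w)$ near $\zeta_0$, cut off inside the inner disk. Then $D\varphi^*$, computed away from $\zeta_0$, is smooth with compact support. We look for a solution $\varphi=\epsilon\varphi^*+\varphi'$, where
\begin{equation}\label{fix}
\varphi'=\mathcal G\big(N(\varphi')-\epsilon D\varphi^*\big).
\end{equation}
This suffices, because $N=0$ on the support of $\varphi^*$.

Fix $\nu\in(\nu'/2,\nu')$. Let $\mathcal B$ be the Banach space of $\varphi'$ for which $\varphi'd\pi$ is continuous and $e^{\nu s}\varphi'$ is bounded on the ends. The inclusion $\mathcal E\subset\mathcal B$ is compact. Put $M=\|\mathcal GD\varphi^*\|_{\mathcal B}+1$.

On the ball of radius $M\epsilon$ in $\mathcal B$, the map $N$ is continuous into the weighted $L^4$ space, by dominated convergence. It is also $o(\epsilon)$ there. Indeed, a neighborhood of the special points of area $\alpha$ contributes $O(\epsilon\alpha^{1/4})$, and its complement contributes $O(\epsilon^2)$. For small $\epsilon$, Schauder's theorem gives a solution of \eqref{fix} in this ball.

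Consider a special point other than $\zeta_0$, of local degree $k'$. The coefficients of $P_\varphi-P$ are sums of products $\varphi_ig_i$, with $g_i$ and $\dbar g_i$ bounded. So these coefficients and their $\dbar$-derivatives are $O(|x-x_*|^{-1+1/k'})$. This bound is in $L^q$ for some $q>2$. The singularity is therefore removable, and the coefficients are continuous.

Near $\zeta_0$ all functions are holomorphic. By Lagrange interpolation, $\epsilon\varphi^*$ contributes the constant $-\epsilon(y-w_0)^k$ to $P_\varphi$. The contribution of $\varphi'$ has holomorphic coefficients of size $O(\epsilon)$. It vanishes at $(x_0,w_0)$, because $\varphi'=O(|\zeta|^{2-k})$ and $\prod_{j\ne i}(w_0-w_j)=O(|\zeta|^{k-1})$. Thus $p'=p_\varphi$ is a curve with the same limits as $p$, and
\[
P_\varphi(x_0,w)=(w-w_0)^k-\epsilon(y-w_0)^k+O(\epsilon|w-w_0|).
\]
This polynomial has a root $w_0+\epsilon^{1/k}(y-w_0)(1+o(1))$.
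\end{proof}

\section{Positivity of linking numbers}\label{positive}

\begin{theorem}\label{pos}
Consider an $m$-convex flow of either kind. Let $L$ be a union of periodic orbits which has $m\ge1$ points and is a quasipositive braid. Then $\lk(L,\mu)>0$ for every ergodic probability measure $\mu$ not carried by $L$.
\end{theorem}

\begin{proof}
\step{1} \emph{Under \textup{(H)}, $\lk(L,\delta)>0$.}
Let $\ell_0\le\ell(1)=0$ be the minimum of $\ell$ over all curves of degree at most $m$. Suppose $\ell(p_L)\le0$. Then $\ell_0$ is attained by a curve of positive degree.

Fix a real $x_0>1$, and a point $y$ of $\delta$ at time $0$. Let $Z$ be the set of roots over $x_0$ of curves with $\ell=\ell_0$. It is non-empty, and it is closed by Proposition~\ref{cpt}. By Proposition~\ref{move}, a point of $Z$ closest to $y$ must be $y$ itself. So there are minimizing curves $p_k$ such that $p_k^\delta$ has zeros tending to infinity. Proposition~\ref{cpt} then gives a curve with $\ell<\ell_0$, which is impossible.

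\step{2} \emph{$\lk(L,\delta)>0$ for every periodic orbit $\delta\not\subset L$.}
If $n(\delta)\le m$, use Lemma~\ref{twist} to replace $\delta$ by a $(p,k)$-cable with $p>m$. This multiplies $\lk(L,\delta)$ by $p$. Pass to a planar flow by Lemma~\ref{planar}, and lower the speed at infinity below $1/m$. A $C^\infty$-small perturbation which keeps $L$ and $\delta$ periodic achieves non-degeneracy. Now (H) holds.

\step{3} \emph{Non-periodic measures.}
Take a non-periodic point in the support of $\mu$. Let $B$ be a small round open disk about it, disjoint from $L$, with $f^j(B)\cap B=\emptyset$ for $1\le j\le m$.

Suppose $y\in B$ first returns to $B$ at $y^+=f^{n(y)}(y)$. Follow $f$ by a Hamiltonian isotopy supported in $B$ which takes $y^+$ to $y$. Orbits meeting $B$ have period greater than $m$, so the new flow is $m$-convex. By STEP 2, the new periodic orbit through $y$ links $L$ at least once:
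\[
\sum_{z\in L}\Big(\sum_{i<n(y)}\Ang(z,f^iy)+\arg(y-z)-\arg(y^+-z)\Big)\ge1 .
\]
Here $\arg(\cdot-z)$ is a continuous branch on $B$. Integrate over $y\in B$. The arguments cancel because $y\mapsto y^+$ preserves $\mu|_B$, and Kac's formula gives $\lk(L,\mu)\ge\mu(B)>0$.
\end{proof}

\section{Open book decompositions}\label{books}

\subsection{The fibered cone of a braid}
Let $\gamma$ be a closed braid in $\R/\Z\times\D$ with one component and $n$ strands, and let $M$ be its exterior. We write classes in $H^1(M;\R)$ as $c=(p,q)$, meaning $p\lk(\cdot,\gamma)+q\,dt$.

Let $\|c\|$ be the Thurston semi-norm. Let $-e(c)$ be the relative Euler class of the planes tangent to the fibers, evaluated on the class dual to $c$. We use the following results of Thurston \cite{thurston}; for (T3) see also \cite{roussarie}.
\begin{itemize}
\item[(T1)] $\|\cdot\|$ is the maximum of finitely many integral linear forms, and $e\le\|\cdot\|$. So $\mathcal T=\{c:\|c\|=e(c)\}$ is a closed convex rational polyhedral cone.
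\item[(T2)] Take a flow on $M$ which is tangent to $\partial M$ and positively transverse to the fibers. The class of any of its cross-sections is interior to $\mathcal T$. This applies to $(0,1)$.
\item[(T3)] An incompressible surface without closed components, whose boundary is transverse to the fibers, can be isotoped to have only saddle tangencies with them. If $h_\pm$ count the tangencies at which the orientations agree or disagree, then $-\chi=h_++h_-$ and $e=h_+-h_-$.
\end{itemize}
By Schwartzman and Fried \cite{schwartzman,fried}, an integral class which is positive on all invariant measures of such a flow is the class of a cross-section.

\begin{lemma}\label{bands}
Let $(p,q)\in\mathcal T$ be integral, with $p>0$ and $q\ge0$. For all large $k$, the $(p,k)$-cable of $\gamma$, together with one more strand encircling all the others $q$ times, is quasipositive. If $(1,0)\in\mathcal T$ then $\gamma$ is quasipositive.
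\end{lemma}

\begin{proof}
Put $N=pn$ and $\omega=\sigma_1\cdots\sigma_{N-1}$, the rotation of $N$ points by $1/N$. Take an incompressible surface $S$ dual to $(p,q)$ which realizes the norm. We may assume that it has no closed components, and that its boundary curves on each torus are coherently oriented and transverse to the fibers. The inner boundary is a $(p,k_0)$-cable of $\gamma$ for some $k_0$. Computing intersection numbers of $S$ with loops shows that the outer boundary is the braid $\omega^{-q}$.

Apply (T3), and put the saddles in distinct fibers. Since $(p,q)\in\mathcal T$, we have $h_-=0$. By orientations, a regular fiber meets $S$ in $N$ arcs joining the holes to the outer boundary, with $p$ arcs at each hole.

There are no closed intersection curves. Such a curve could not enclose a hole without crossing an arc. It would thus bound a disk in the fiber, and hence a disk in $S$. That disk would contain a center tangency.

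Between saddles, sliding along the arcs is an isotopy from the inner braid to the outer braid. At a saddle two arcs exchange their inner end points. This inserts a half twist whose sign is that of the tangency, as usual for braid foliations \cite{BF}. (The model is the Seifert surface of the closure of $\sigma_1$, a cross-section of the rotation by $1/2$.) So the $(p,k_0)$-cable is conjugate to $\omega^{-q}$ times a product of bands. For $(p,q)=(1,0)$ this proves the last statement.

Increasing $k_0$ to $k$ inserts further bands. One turn of the extra strand is the braid $\beta=\sigma_N\cdots\sigma_1\sigma_1\cdots\sigma_N$, which commutes with all braids on the first $N$ strands. Finally $\beta\omega^{-1}=\sigma_N\cdots\sigma_1\cdot\omega\sigma_N\omega^{-1}$ is quasipositive, and hence so is $\beta^q\omega^{-q}$.
\end{proof}

\begin{propn}\label{qp}
Every periodic orbit $\gamma$ of a convex disk flow is quasipositive. Consequently $\lk(\gamma,\mu)>0$ for every ergodic measure $\mu$ not carried by $\gamma$.
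\end{propn}

\begin{proof}
Among the classes $(p,q)\in\mathcal T$ with $p>0$ and $q\ge0$, choose one with $q/p$ minimal. By (T1) and (T2) it exists, and we can take it integral with $p\ge3$. Suppose that $q>0$, and put $m=p\,n(\gamma)+1$.

By Lemma~\ref{planar}, the braid $\gamma$ is an orbit of an $m$-convex planar flow. Use Lemma~\ref{twist} to give it torsion $k/p$, with $k$ large and prime to $p$. Change the speed on some circle far out to $q$. Let $L$ consist of an orbit very close to $\gamma$ and a fixed point on that circle. It has $m$ points, and it is quasipositive by Lemma~\ref{bands}.

Realize $M$ as an invariant region. Its outer boundary is a round torus inside the chosen circle. Its inner boundary is a small invariant torus enclosing $\gamma$ and the cable. On $M$ the class $\lk(\cdot,L)$ is $(p,q)$. By Theorem~\ref{pos} it is positive on all invariant measures, so it is interior to $\mathcal T$. This contradicts minimality.

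Hence $(1,0)\in\mathcal T$. Apply Lemma~\ref{bands} and Theorem~\ref{pos}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}
Use the disk flow of Lemma~\ref{model}. A periodic orbit $\gamma\ne P_0$ is a product of bands whose permutation is an $n(\gamma)$-cycle. So its exponent sum is at least $n(\gamma)-1$, and
\[
\theta(\gamma)\ge\tau(\gamma)+n(\gamma)-1>0 .
\]
Also $\theta(P_0)=\rho(P_0)-1>0$. Every periodic orbit links positively with every ergodic measure not carried by it. This is Proposition~\ref{qp}, except when $P_0$ is involved, in which case it follows from the boundedness of the return time.

Let $L=\gamma_1\cup\dots\cup\gamma_k$. By \cite[Theorem 1.3]{SFS}, $L$ binds an open book whose pages are global surfaces of section provided two conditions hold:
\begin{itemize}
\item each $\gamma_i$ has positive rotation number relative to a Seifert surface of $L$;
\item $L$ links positively with every invariant probability measure on $S^3\setminus L$.
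\end{itemize}
The rotation number in question is $\theta(\gamma_i)+\sum_{j\ne i}\lk(\gamma_i,\gamma_j)>0$. The second condition follows by ergodic decomposition. The open book supports $\xi$, so its pages have Euler characteristic $-\slk(L)$ \cite{EV}. \qed

\section{Right-handedness}\label{right}

We prove Theorem~\ref{thmB}. By the previous section, it remains to show that $\lk(\mu,\nu)>0$ for non-periodic ergodic probability measures $\mu,\nu$ of the disk flow. Supports are taken in the open disk.

If the two supports share a non-periodic point, let $B_1=B_2$ be a small round disk about it. Otherwise let $B_1$ and $B_2$ be small disjoint round disks about non-periodic points of the supports of $\mu$ and $\nu$, each missing the other support. We choose coordinates in which the area form is constant on $B=B_1\cup B_2$. Given $M$, we can make the disks so small that all return times to $B$ exceed $M$.

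For almost every $(y,z)\in B_1\times B_2$, the two points lie on different orbits and have first returns $y^+\in B_1$ and $z^+\in B_2$.

\step{1} \emph{There is a Hamiltonian isotopy $g_t$ supported in $B$, with $g_1(y^+)=y$ and $g_1(z^+)=z$, which turns every tangent vector by at most a universal constant. If $B_1=B_2$, we can arrange that the argument of $g_t(y^+)-g_t(z^+)$ has negative total variation.}

A half twist in a thin ellipse moves one end of a segment to the other. It fixes any given point off the segment, and changes the argument seen from that point by less than $1/2$. It is an affine conjugate of a radial twist, so it turns tangent vectors by a bounded amount.

If $B_1\ne B_2$, one such move in each disk suffices. If $B_1=B_2$, move $y^+$ to a generic point, then $z^+$ to $z$, and then the generic point to $y$. Finish with a radial twist making two negative turns on a disk containing $y$ and $z$.

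\step{2} \emph{For $M$ large, the flow of $f$ followed by $g_t$ is convex.}

Periodic orbits missing $B$ are unchanged. Any other periodic orbit consists of first-return segments of $f$ and passages through $g_t$. By (U) and Lemma~\ref{model}(2), along each segment the rotation of any vector plus the number of iterates is at least $c'M-C'$. The constants $c',C'>0$ do not depend on the size of $B$. Each passage through $g_t$ loses a bounded amount. So $\tau+n>1$ for large $M$, uniformly in $(y,z)$.

\step{3} \emph{Conclusion.}
By Proposition~\ref{qp}, the new periodic orbits through $y$ and $z$ link at least once. Their linking number is
\begin{align*}
\sum_{i<n(y),\ j<n(z)}\Ang(f^iy,f^jz)&+\sum_{0<j<n(z)}\big[\arg(y-f^jz)-\arg(y^+-f^jz)\big]\\
&+\sum_{0<i<n(y)}\big[\arg(z-f^iy)-\arg(z^+-f^iy)\big]+E .
\end{align*}
Here $n(\cdot)$ is the return time, the arguments are bounded continuous branches on $B_1$ and $B_2$, and $E$ is the variation of $\arg(g_t(y^+)-g_t(z^+))$.

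Integrate against $\mu\times\nu$ over $B_1\times B_2$. By Kac's formula, the first sum gives $\lk(\mu,\nu)$. The next two give zero, because the return maps preserve the measures. If $B_1\ne B_2$, then $E=\arg(y-z)-\arg(y^+-z^+)$ also integrates to zero. If $B_1=B_2$, then $E<0$. In both cases $\lk(\mu,\nu)\ge\mu(B_1)\nu(B_2)>0$. \qed

\section{A dynamically convex flow which is not right-handed}\label{example}

We construct an area-preserving map with nested periodic disks $D_0\supset D_1\supset\cdots$ whose centers link consecutively only once. Each stage needs a large change of the return map to $D_n$. We obtain it from a very small change of the map itself, made at places where $D_n$ has been strongly stretched.

\subsection{Magnifying shears}
A \emph{profile} is a smooth compactly supported function on $\R$ with integral zero. The \emph{letters} are the shears
\[
V_F(u,v)=(u,v+F(u)),\qquad H_F(u,v)=(u-F(v),v).
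\]
Each comes with the isotopy obtained by scaling its profile $F$. A word in these letters is \emph{balanced} if deleting all letters of either type leaves a word that cancels freely.

Suppose $|F|\le a$ and $F$ is supported in $[-a,a]$. Take a profile $E$ supported in $[-6a,6a]$, with $|E|\le3a$ and $E=3a$ on $[-a,a]$. Then
\[
K_F=V_FH_EV_F^{-1}H_E^{-1}
\]
equals $V_F$ on $[-a,a]^2$, and is supported in the disk of radius $10a$.

Let $D$ be a disk of radius $\varrho\le1$ about $0$, and let $j$ be large. Put
\[
\Lambda=\Big(\frac{3+\sqrt5}2\Big)^j,\qquad W=\frac{\varrho}{2000j},\qquad r=\frac W\Lambda,\qquad Q=[-r,r]^2 .
\]

\begin{lemma}\label{magnify}
There is a diffeomorphism $\phi$ of $D$, the product of two rotated copies of maps $K_F$ with $a=\varrho/20$, with the following property. To each letter with profile supported in $[-r/4,r/4]$ one can assign a compactly supported Hamiltonian diffeomorphism $\sigma$ of $D$. Put $\hat V=\phi^{-j}\sigma\phi^j$ for vertical letters and $\hat H=\phi^j\sigma\phi^{-j}$ for horizontal ones.

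Let $\mathbf w$ be a word of at most $72$ such letters, with profiles bounded by $\kappa r$, where $\kappa>0$ is a small universal constant. Let $\hat{\mathbf w}$ be the corresponding product. Then:
\begin{enumerate}
\item $\hat{\mathbf w}=\mathbf w$ on $\frac34Q$, isotopies included, and $\hat{\mathbf w}$ moves points by at most $C\max|F|$.
\item If $\mathbf w$ is balanced, $\hat{\mathbf w}$ is the identity outside $\frac34Q$.
\item If all $|F'|\le10$, tangent vectors at points outside $\frac34Q$ turn by at least $-3/4$.
\item If $F(u)=r\tilde F(u/r)$, the Hamiltonian of $\sigma$ has $C^k$-norm at most $C_k\Lambda^{-2}W^{-k}\|\tilde F\|_{C^k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_0$ be odd, with $F_0(u)=u$ on $[-1,1]$, $0\le F_0'\le1$ and $|F_0|\le2$. Put $\phi_0=H_{-F_0}V_{F_0}$. Its derivative has non-negative entries, bounded by those of $D\phi_0(0)=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. So $\|D\phi_0^{\pm j}\|\le\Lambda$. Also $D\phi_0$ preserves the first quadrant and $D\phi_0^{-1}$ preserves the second.

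Let $\mathsf B$ be the square of half-width $1/10$ about $0$, with sides along the eigendirections. The map $\phi_0$ is linear on it. A point leaving $\mathsf B$ enters the first or third quadrant. There the modulus of its unstable coordinate keeps increasing, so it never returns.

Rotate and rescale so that $\mathsf B=[-W,W]^2$ and the $u$-axis is unstable. During $j$ forward or backward iterates, $\mathsf B$ stays within distance $a/2$ of the origin. We may therefore replace the two shears by rotated maps $K_F$ without affecting these iterates. This defines $\phi$. Since points do not return, $\phi^{-j}\mathsf B\cap\phi^j\mathsf B=Q$, and $\phi^{\pm j}$ are linear on $Q$.

For $V_F$, let $\sigma$ be the time-one map of the Hamiltonian $h(u)\chi(v/W)$. Here $h$ has compact support, $h'(u)=\Lambda^{-1}F(u/\Lambda)$, and $\chi$ is supported in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$. For $H_F$ exchange the roles of $u$ and $v$. Then (4) is clear. The map $\sigma$ moves points by at most $C\Lambda^{-1}\max|F|$, which gives (1).

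The vertical letters are supported in $\phi^{-j}([-\frac W4,\frac W4]\times[-W,W])$, and they preserve this set. The horizontal letters preserve the analogous set, and the two sets meet only in $\frac14Q$. A trajectory starting outside $\frac34Q$ avoids $\frac12Q$, so only letters of one type move it. This gives (2).

For (3), suppose the vertical letters act; the other case is symmetric. The derivative along the isotopy is $D\phi^{-j}\cdot A\cdot D\phi^j$ with $\|A-I\|\le C\Lambda^{-2}$. Take the vector which $D\phi^j$ sends to the bisector of the quadrant preserved by $D\phi^{-j}$. This vector and all its images lie in that quadrant, so it turns by at most $1/4$ in absolute value. The rotations of any two vectors differ by at most $1/2$.
\end{proof}

\subsection{The inductive step}
Let $R_\alpha$ be the rotation by $\alpha$. Consider a map of $D$ of the form $R_{1/b}\circ g$, with $g$ compactly supported. We compute its torsions and linking numbers from a compactly supported isotopy to $g$, followed by the rotation. They do not depend on the choice of that isotopy.

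\begin{lemma}\label{induct}
Let $j,j',b'$ be large and $b=600j'$. There is a word $\mathbf w$ as in Lemma~\ref{magnify}, with $\|\tilde F\|_{C^k}\le b^{C_k}$ for all its letters, such that $g=R_{1/b}\circ\hat{\mathbf w}$ has the following properties.
\begin{enumerate}
\item It cyclically permutes disjoint round disks $D^0,\dots,D^{b-1}$ of radius $\kappa r/(1000b^4)$. On $D^0$, the map $g^b$ is the rotation by $1/b'$ about the center.
\item Let $\phi'$ be the map of Lemma~\ref{magnify} for $D^0$ and $j'$. There are $0<i_1<\dots<i_{144}<b$ such that $g^{i_l}|_{D^0}$ is $\phi'^{\,j'}$ for odd $l$, and $\phi'^{\,-j'}$ for even $l$, followed by a rigid motion.
\item The center of $D$ is fixed. All periodic orbits outside the disks $D^i$ satisfy $\tau+n>1$.
\item For periodic orbits in the disks, $\tau+n$ and linking numbers are the same in $D$ as for the return map to $D^0$. An orbit making one lap through the disks links the center of $D$ once. This remains true if $g$ is modified by maps compactly supported in the disks.
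\end{enumerate}
\end{lemma}

\begin{proof}
Put $R=\kappa r/10$ and $d=R/b^4$. Let $D^i$ be the disk of radius $d/100$ about
\[
c_i=(u_i,v_i)=Re^{2\pi\sqrt{-1}\,(i+1/4)/b}.
\]
The $u_i$ are pairwise at least $R/b^2$ apart, and $|u_i|\ge R/b$. The same holds for the $v_i$.

\step{1} \emph{Rotating the disks.}
Let $\psi$ be odd and supported in $[-1,1]$, with $\psi(u)=u$ on $[-\frac12,\frac12]$ and $-10\le\psi'\le1$. Given angles $\alpha_i\in[-1,1]$, consider the word $(V_{F_1}H_{F_2}V_{F_1})^4$, where
\[
F_1(u)=d\sum_i\tan\Big(\frac{\pi\alpha_i}4\Big)\psi\Big(\frac{u-u_i}d\Big),\qquad
F_2(v)=d\sum_i\sin\Big(\frac{\pi\alpha_i}2\Big)\psi\Big(\frac{v-v_i}d\Big).
\]
On $D^i$ it is the rotation by $\alpha_i$ about $c_i$.

Let $\mathbf t$ be this word with all $\alpha_i=\eta-1$, where $\eta=1/(bb')$. The slope of each of its profiles is everywhere at least its value on the disks. The rotation of a vector is monotone in these slopes. Together with Lemma~\ref{magnify}(3), this shows that
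\begin{equation}\label{loss}
\hat{\mathbf t}\ \text{ turns every tangent vector of $D$ by at least }\eta-1 .
\end{equation}
The map $R_{1/b}\circ\hat{\mathbf t}$ takes $D^i$ rigidly onto $D^{i+1}$. Let $A_i$ be its $i$-th iterate on $D^0$. Then $A_b$ is the rotation by $b\eta=1/b'$.

\step{2} \emph{Stretching the disks.}
Choose maps $k_0,\dots,k_{b-1}$ of $D^0$, each of which is the identity, a factor of $\phi'$, or the inverse of a factor. Choose them so that the products $k_{i-1}\cdots k_0$ visit $\phi'^{\,j'}$ and $\phi'^{\,-j'}$ alternately, $144$ times in all, and end at the identity. This takes $576j'<b$ steps.

We need a balanced word acting as $A_ik_iA_i^{-1}$ on $D^i$, and as the identity elsewhere. Let $\mathbf b$ be a word from STEP 1, followed by a vertical letter translating each $D^i$ onto the $u$-axis. So $\mathbf b$ rotates the disks by prescribed angles and puts them in a row.

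Let $V$ be the vertical letter whose profile is a sum of translates of profiles $\pm F$ to selected points $u_i$. The commutator $[V,H_E]$ is the product of the corresponding translates of $K_{\pm F}$, and $[H_E,V]$ is its inverse. Hence $\mathbf b^{-1}[V,H_E]\mathbf b$ applies arbitrarily rotated copies of $K_{\pm F}$ on the selected disks, and is the identity elsewhere.

One word of this form and one with $[H_E,V]$ together give the required balanced word $\mathbf s$, of $60$ letters. By Lemma~\ref{magnify}, $\hat{\mathbf s}=\mathbf s$. Put $\mathbf w=\mathbf t\mathbf s$. Then (1) and (2) hold. All profiles vary on scales at least $r/b^6$, which gives the bounds on $\tilde F$.

\step{3} \emph{Torsions and linking numbers.}
Outside the disks, $g=R_{1/b}\circ\hat{\mathbf t}$. The map $\hat{\mathbf t}$ fixes all points with $|z|\le R/(2b)$, and moves the others by at most $Cd$. For those others, $g$ changes $\arg z$ by $1/b+O(b^{-3})$. So the center, where $\tau=1/b$, is the only periodic point of period less than $b$. For $n\ge b$, \eqref{loss} gives $\tau+n\ge n/b+n\eta>1$. This proves (3).

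One lap through the disks has length $b$. Apart from compactly supported maps of $D^0$, it turns vectors by $b(1/b+\eta-1)=1/b'+1-b$. Compared with the return map, each lap thus adds $1-b$ to the torsion and $b-1$ to the period. For two orbits, each pair of laps adds $1-b$ from this rotation, and $b-1$ from the braid of the centers $c_i$. That braid links the center of $D$ once. This proves (4).
\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}
Let $j_n=(n+n_0)!$ with $n_0$ large, and put $b_n=600j_{n+1}$ and $T_n=b_0\cdots b_{n-1}$. Let $f_0=R_{1/b_0}$ on $\D$, and let $D_0$ be a smaller concentric disk.

Suppose $f_n$ has a round periodic disk $D_n$ of period $T_n$, with return map the rotation by $1/b_n$. Let $\mathbf w_n$ be given by Lemma~\ref{induct} for $(j,j',b')=(j_n,j_{n+1},b_{n+1})$, and let $D_{n+1}$ be the disk $D^0$ of that lemma. We define $f_{n+1}$ so that its return map to $D_n$ is $R_{1/b_n}\circ\hat{\mathbf w}_n$.

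For $n=0$, put $f_1=f_0\circ\hat{\mathbf w}_0$. For $n\ge1$, use the $144$ disks of Lemma~\ref{induct}(2) at the previous stage. Assign the letters of $\mathbf w_n$, in order, to such disks of the right parity. On each assigned disk, precompose $f_n$ with the map $\sigma$ of its letter, transported by the rigid motion. This changes the return map to $D_n$ as required.

Let $\Lambda_n$ and $W_n$ be the constants for $D_n$ and $j_n$. The Hamiltonians used at stage $n\ge1$ have $C^k$-norm at most $\Lambda_n^{-2}W_n^{-k}b_n^{C_k}$. We have $W_{n+1}\ge W_n/(\Lambda_nb_n^6)$. Hence $\log(1/W_n)=O(j_{n-1})=o(j_n)$, and also $\log b_n=o(j_n)$. For each $k$ the norms are therefore eventually smaller than $\Lambda_n^{-1}$. So $f_n$ converges in $C^\infty$ to an area-preserving diffeomorphism $f$.

A periodic orbit of $f$ cannot meet all the disks $D_n$, since $T_n\to\infty$. If it misses $D_0$, it has $\tau=1$. Otherwise it meets some $D_n$ but not $D_{n+1}$, and it satisfies \eqref{convex} by Lemma~\ref{induct}(3) and (4).

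Let $\gamma_n$ be the orbit of the center of $D_n$. By Lemma~\ref{induct}(4), $\lk(\gamma_n,\gamma_{n+1})=1$. Along a subsequence, $\gamma_n/T_n$ and $\gamma_{n+1}/T_{n+1}$ converge to invariant probability measures $\mu$ and $\nu$. These give mass $1/T_l$ to each iterate of $D_l$, so they have no atoms. Since $\Ang$ is bounded and continuous off the diagonal,
\[
\lk(\mu,\nu)=\lim\frac1{T_nT_{n+1}}=0 .
\]
Hence some pair of non-periodic ergodic components has $\lk\le0$.

It remains to realize $f$ as a return map. Rescale the construction so that $D_0$ is very small. Then the action function of $f$, normalized to equal $1/b_0$ near $\partial\D$, is positive everywhere. By \cite[Proposition 2.1]{hutchings} and its proof, $f$ with this isotopy is the return map of a disk-like section of a smooth Reeb flow on $S^3$. The boundary orbit has $\theta=b_0$, so $\rho=b_0+1$. All other periodic orbits have $\rho=\tau+n>1$, as in Lemma~\ref{model}. This flow is dynamically convex and is not right-handed. \qed

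\end{document}
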